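\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,geometry,hyperref}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\bP}{\mathbb P}
\newcommand{\calT}{\mathcal T}
\newcommand{\calF}{\mathcal F}
\newcommand{\calH}{\mathcal H}
\newcommand{\calN}{\mathcal N}
\newcommand{\calB}{\mathcal B}
\newcommand{\calU}{\mathcal U}
\newcommand{\eps}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ti}{\widetilde}
\newcommand{\ud}{\,\mathrm d}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Generic regularity for the harmonic map heat flow]{Generic regularity for the harmonic map heat flow\\ on surfaces}
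\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the harmonic map heat flow from a closed surface to a closed manifold, driven by an external field, at arbitrary energy. We prove that for almost every field a singularity can form only if a stable harmonic sphere bubbles off. If the target has no such sphere, as is the case for $\Sp^d$ with $d\ge3$, then arbitrarily weak noise prevents blow-up almost surely. Moreover, an arbitrarily small smooth field then makes the flow deform any given map into a harmonic map. Without a field, we show that the singularities of generic initial data contain a stable sphere whenever their smallest bubbles are unique up to symmetries.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

Let $\Sigma$ be a closed Riemannian surface and let $N\subset\R^m$ be a closed submanifold. Write $P(y)$ for the orthogonal projection onto $T_yN$. The energy and the tension of $u:\Sigma\to N$ are
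\[
E(u):=\frac12\int_\Sigma|\na u|^2,\qquad \calT(u):=P(u)\Delta u .
\]
We consider the harmonic map heat flow with an external field $f=f(t,x)\in\R^m$,
\begin{equation}\label{eq:flow}
\p_tu=\calT(u)+P(u)f,\qquad u(0)=u_0\in C^\infty(\Sigma;N).
\end{equation}
On a time interval $[0,T]$ we take $f$ in $\calF_T:=C([0,T];C^4(\Sigma;\R^m))$. Either the solution exists on $[0,T]$, or
\[
G(t):=\|\na u(t)\|_{L^\infty}
\]
tends to infinity as $t$ increases to some $T_+\le T$. In the second case we say that it \emph{blows up}.

Eells and Sampson \cite{ES} introduced the flow with $f=0$ in order to deform maps into harmonic maps, and they succeeded when $N$ has non-positive curvature. On surfaces, Struwe \cite{Struwe} showed that the only obstruction is the bubbling of \emph{harmonic spheres}, that is, non-constant harmonic maps $\Sp^2\to N$. Chang, Ding and Ye \cite{CDY} showed that bubbling can occur in finite time. This paper is about which singularities survive a small perturbation.

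For a map $u$ and a field $w$ tangent to $N$ along $u$, set
\[
Q_u(w):=\int |Dw|^2-\sum_{i=1}^2\langle R(w,\p_iu)\p_iu,w\rangle=\langle H_uw,w\rangle_{L^2}.
\]
Here $D$ is the pull-back connection, $R$ is the curvature of $N$, and $H_u$ is the Jacobi operator. A harmonic sphere $\om$ is \emph{stable} if $Q_\om\ge0$. Many targets contain harmonic spheres but no stable ones. Examples are:
\begin{itemize}
\item the round spheres $\Sp^d$ with $d\ge3$ \cite{Leung};
\item the simply connected compact irreducible symmetric spaces with $\pi_2=0$ \cite{BRS};
\item the closed simply connected manifolds of dimension at least four with positive isotropic curvature \cite{MM}.
\end{itemize}
For these targets Struwe's criterion does not exclude blow-up. Indeed, every singular flow into $\Sp^2$ is also a singular flow into $\Sp^d$.

\subsection{Statement of the results}

\begin{defn}[Non-degenerate noise]\label{def:noise}
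A Gaussian probability measure $\bP$ on $\calF_T$, with any mean, is \emph{non-degenerate} if its Cameron--Martin space $\calH$ contains $C_c^\infty((0,T)\times\Sigma;\R^m)$ and, for some $k\in\mathbb N$ and $B>0$,
\[
\|h\|_{\calH}\le B\|h\|_{C^k([0,T]\times\Sigma)}\qquad\text{for all }h\in C_c^\infty((0,T)\times\Sigma;\R^m).
\]
\end{defn}

An example is the law of $\eps\sum_j(1+\nu_j)^{-s/2}\beta_j(t)\varphi_j(x)$. Here $s>6$, the $\beta_j$ are independent Brownian motions, and $(\varphi_j)$ is an orthonormal basis of $L^2(\Sigma;\R^m)$ with $-\Delta\varphi_j=\nu_j\varphi_j$. In this example $B\simeq\eps^{-1}$. Raising $s$ and integrating repeatedly in time gives examples with any finite degree of smoothness.

\begin{mainthm}[Generic regularity]\label{thm:1}
Suppose that $N$ contains no stable harmonic sphere. Let $u_0\in C^\infty(\Sigma;N)$ and $T<\infty$.

\emph{(Random fields)} If $\bP$ is non-degenerate, then the solution of \eqref{eq:flow} exists on $[0,T]$ for $\bP$-almost every $f$. More precisely, for each $M$ there are $\alpha,C,\Lambda_0>0$, depending only on $\Sigma,N,u_0,T,M,k$, such that
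\begin{equation}\label{eq:tail}
\bP\Big(\|f\|_{\calF_T}\le M\ \text{ and }\ \sup_tG(t)>\Lambda\Big)\le CB\Lambda^{-\alpha}\qquad\text{for all }\Lambda\ge\Lambda_0 .
\end{equation}

\emph{(Generic fields)} The fields for which the solution exists on $[0,T]$ form an open and dense subset of $C^\infty([0,T]\times\Sigma;\R^m)$.

\emph{(Deformation to a harmonic map)} For every $k$ and every $\eps>0$ there is $f\in C_c^\infty((0,\infty)\times\Sigma;\R^m)$ with $\|f\|_{C^k}<\eps$ for which the solution is global and $\sup_{t\ge0}G(t)<\infty$. Along a sequence of times tending to infinity, this solution converges smoothly to a harmonic map homotopic to $u_0$.
\end{mainthm}

\begin{rem}
Much is known about the structure of a given singularity. Bubble decompositions along suitable times go back to \cite{Struwe,DT,QT}. For the target $\Sp^2$, Jendrej, Lawrie and Schlag \cite{JLS} obtained a decomposition along every sequence of times. They asked whether the bubbles are independent of the sequence. Continuity of the limit at the blow-up time was proved by Waldron \cite{Wal} for $\Sp^2$. Rupflin, Waldron and Woodward \cite{RWW} treat this question for solutions with isolated bubbles.

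Less is known about how common singularities are, and the existing work concerns the target $\Sp^2$. Rapha\"el and Schweyer \cite{RS} found a blow-up regime that is stable within a symmetry class. D\'avila, del Pino and Wei \cite{DDW} constructed singularities that are stable up to codimension one without symmetry. Van den Berg and Williams \cite{BW} gave formal and numerical evidence that blow-up is non-generic. Hocquet \cite{Hoc} showed that it persists under corotational noise, and raised the question of non-degenerate noise. For controlled flows see Xiang \cite{Xiang}. To our knowledge, Theorem~\ref{thm:1} is the first generic regularity theorem for this flow that applies to targets with harmonic spheres and needs neither symmetry nor a bound on the energy.
\end{rem}

Theorem~\ref{thm:1} comes from a principle that holds for every target. To state it we single out the smallest bubbles.

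\begin{defn}[Smallest bubbles]
Let $u$ blow up at $T_+$ and let $s_n\to T_+$. A \emph{smallest bubble} along $(s_n)$ is a non-constant $C^2_{\rm loc}(\R^2)$ limit of a subsequence of the maps
\[
y\mapsto u\big(s_n,\exp_{x_n}(y/G(s_n))\big),
\]
for some points $x_n\in\Sigma$ and some isometric identifications $T_{x_n}\Sigma\simeq\R^2$. We write $\calB(u)$ for the set of smallest bubbles along all sequences $s_n\to T_+$. We write $t_n$ for the first time at which $G=2^n$.
\end{defn}

A non-constant harmonic map $\R^2\to N$ of finite energy extends to a harmonic sphere \cite{SU}, and we identify the two.

\begin{mainthm}[Generic singularities contain stable spheres]\label{thm:2}
Let $N$ be any closed manifold, let $u_0\in C^\infty(\Sigma;N)$, and let $\bP$ be non-degenerate. For $\bP$-almost every $f$ the following holds. If the solution blows up, then there is a set $\mathcal I\subset\mathbb N$ of density one such that every smallest bubble along $(t_n)_{n\in\mathcal I}$ is a stable harmonic sphere. Such bubbles exist.
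\end{mainthm}

Our last theorem concerns the equation without a field. It applies in particular when the smallest bubbles do not depend on the sequence of times, which is the situation asked about in \cite{JLS}.

\begin{mainthm}[Generic initial data]\label{thm:3}
Let $N$ be any closed manifold and let $f=0$. There is a residual set of $u_0\in C^\infty(\Sigma;N)$ with the following property. Suppose that the solution blows up in finite time, and that $\calB(u)$ is at most countable modulo rigid motions of $\R^2$ and isometries of $N$. Then $\calB(u)$ contains a stable harmonic sphere.
\end{mainthm}

\begin{cor}\label{cor:8pi}
Let $N=\Sp^d$ with $d\ge3$, and let $f=0$. For a residual subset of the smooth data with $E(u_0)<8\pi$, the solution is smooth for all time.
\end{cor}

\begin{rem}[The hypothesis of Theorem~\ref{thm:1} cannot be dropped]
The following example uses the mechanism found by Qing \cite{Qing} and Topping \cite{Top}. Let $\Sigma=\mathbb T^2$ be flat with area one. Let $N=\mathbb T^2\times\Sp^1\times\Sp^2$ carry the metric $a(z)g_{\mathbb T^2}+\mathrm dz^2+b(z)g_{\Sp^2}$. Assume $a,b\ge1$, with $a=1$ only at $z=0$ and $b=1$ only at $z=\pi$. Consider maps whose three components are homotopic to the identity, null-homotopic, and of degree one. The infimum of their energies is $1+4\pi$.

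Suppose such maps satisfy $E(u_j)\to1+4\pi$ and $\|\calT(u_j)\|_{L^2}\to0$. By \cite{DT,QT}, a subsequence converges to a bubble tree with connected image and energy $1+4\pi$. This value of the energy forces $z$ to be constant on each component of the tree. It also forces $z=0$ on the body and $z=\pi$ on some bubble, which contradicts connectedness.

Hence for some $\eps_0>0$ we have $\|\calT(u)\|_{L^2}\ge\eps_0$ whenever $E(u)\le1+4\pi+\eps_0$. If $\sup_t\|f(t)\|_{L^2}\le\eps_0/2$, the energy of a solution starting in this region decreases at a rate of at least $\eps_0^2/2$. So every such solution blows up by time $2/\eps_0$.
\end{rem}

\begin{rem}
Our theorems fall short of a complete answer in three respects. They say nothing about the target $\Sp^2$, whose harmonic spheres are all stable. We do not know whether the countability hypothesis in Theorem~\ref{thm:3} can be removed. Finally, our fields are continuous in time, so white noise is not covered.
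\end{rem}

\subsection{Summary of the proof}

The idea that perturbations remove unstable singularities is due to Colding and Minicozzi \cite{CM} for the mean curvature flow, where the flow is perturbed at finitely many times; see also \cite{CCMS}. For the dynamics near one fixed unstable bubble of the critical semilinear heat equation, see \cite{CMR}. For the avoidance of unstable equilibria under noise in finite dimensions, see \cite{Pem}. The difficulty here is that there is no fixed bubble. The number, the scales and the shapes of the bubbles may keep changing, and unstable directions may appear and disappear.

We therefore do not follow the bubbles. At time $t_n$ put $\lam_n=2^{-n}$, and let $S_n\lam_n^2$ be the time that the solution needs to move a distance $\delta\lam_n$ in $L^2$. We call this time interval the $n$-th \emph{stage}. The stages are disjoint, and the $n$-th stage dissipates an energy of at least $\delta^2/S_n$. Thus a singular solution satisfies
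\[
\sum_nS_n^{-1}<\infty .
\]
Comparing disjoint time intervals with the total dissipation is also the last step in \cite{JLS}.

During one stage the Jacobi operator is almost constant. If it has a negative eigenvalue of size $\lam_n^{-2}$, then a short pulse in the field is amplified by a factor $e^{cS_n}$. To prove this we use a spectral gap, which exists because the energy is bounded, and the logarithmic convexity method of Agmon and Nirenberg \cite{AN}. A pulse at scale $\lam_n$ costs only a power of $\lam_n^{-1}$ in $C^k$. So the probability that an unstable stage has $S_n\ge Ln$ is summable in $n$ if $L$ is large. Since $\sum1/n=\infty$, almost all stages of a singular solution must be stable.

In Theorem~\ref{thm:3} we can perturb only once. There the countability hypothesis provides one spectral gap that persists up to the blow-up time.

\subsection{Notational conventions}

Let $\lam\in(0,1]$. To work \emph{at scale $\lam$} is to multiply the metric of $\Sigma$ and the time by $\lam^{-2}$, and the field by $\lam^2$. This preserves \eqref{eq:flow}, $E$, $Q_u$ and $\int\|\p_tu\|_{L^2}^2\ud t$. It multiplies $H_u$ by $\lam^2$ and $L^2$ norms by $\lam^{-1}$. The rescaled surfaces have uniformly bounded geometry, so the constants in Sobolev, elliptic and parabolic estimates do not depend on $\lam$.

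We write $\|\cdot\|$ for the $L^2$ norm, $D_t=P(u)\p_t$, and $\mu_1(u)\le\mu_2(u)\le\cdots$ for the eigenvalues of $H_u$. Unless we say otherwise, $C$ and $c$ depend only on $\Sigma$ and $N$.

\section{Preliminaries}

\subsection{Properties of the heat flow}

We collect the standard local theory; see \cite{ES,Struwe}.

\begin{lem}[Local theory]\label{lem:local}
Let $u_0$ be smooth and let $f\in\calF_T$.
\begin{enumerate}
\item There is a unique maximal solution of \eqref{eq:flow}. It is continuous in time with values in $C^5$, and $C^1$ in time with values in $C^3$. On compact time intervals it depends continuously on $(u_0,f)$, and smoothly if $f$ is smooth. We have $G\le C(1+G(0))$ on a time interval that depends only on $G(0)$ and $\|f\|_{\calF_T}$.
\item The energy inequality holds:
\begin{equation}\label{eq:energy}
E(u(t))+\frac12\int_0^t\|\p_tu\|^2\le E(u_0)+\frac12\int_0^t\|f\|^2 .
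\end{equation}
\item There is $C_0=C_0(\Sigma,N)$ with the following property. If $\lam^2\|f\|_{\calF_T}\le1$ and $G\le4/\lam$ on $[t-\lam^2,t]$, then $\|\na u(t)\|_{C^4}\le C_0$ at scale $\lam$.
\end{enumerate}
\end{lem}

Part (2) follows from $\frac{\mathrm d}{\mathrm dt}E=-\|\p_tu\|^2+\langle f,\p_tu\rangle$. For (3), note that $(\p_t-\Delta)u$ is bounded at scale $\lam$, and iterate the interior estimates for the heat equation.

We call a map \emph{regular} at scale $\lam$ if $\|\na u\|_{C^4}\le C_0$ at that scale. If $u$ and $u'$ are regular, the Gagliardo--Nirenberg inequality gives
\begin{equation}\label{eq:interp}
\|u-u'\|_{C^3}\le C\|u-u'\|^{1/3}.
\end{equation}

\begin{lem}[Slow solutions are almost harmonic]\label{lem:slow}
Work at scale $\lam$. Let $u$ be a solution that is regular on a time interval $J$ of length at least one. Suppose that $\|f(t)\|_{C^1}\le\delta\le1$ and $\|u(t)-u(t')\|\le\delta$ for all $t,t'\in J$. Then
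\[
\|\calT(u(t))\|_{C^1}+\|\p_tu(t)\|_{C^1}\le C\delta^{1/3}\qquad\text{for all }t\in J .
\]
\end{lem}

\begin{proof}
By \eqref{eq:interp}, $\calT(u(t))$ varies by at most $C\delta^{1/3}$ in $C^1$ over $J$. Its average over $[s,s+1]\subset J$ equals $u(s+1)-u(s)-\int_s^{s+1}P(u)f$. This is also $O(\delta^{1/3})$ in $C^1$.
\end{proof}

\begin{lem}[The smallest scale varies slowly]\label{lem:alltimes}
Let $f=0$ and let $u$ blow up at $T_+<\infty$. For $t$ close to $T_+$, the map $u(t)$ is regular at scale $1/G(t)$. At that scale, $\|\p_tu(t)\|_{C^1}\to0$ as $t\to T_+$.
\end{lem}

\begin{proof}
Call $t$ \emph{good} if $G\le2G(t)$ on $[t-2G(t)^{-2},t]$. In that case $u$ is regular at scale $1/G(t)$ on $[t-G(t)^{-2},t]$. The dissipation on this interval tends to zero as $t\to T_+$. So the Cauchy--Schwarz inequality and Lemma~\ref{lem:slow} give the conclusion along good times.

The function $G$ is locally Lipschitz, with $|G'|\le\|\na\p_tu\|_{L^\infty}$. Hence $|(G^{-2})'|\le1/100$ at almost every good time close to $T_+$. Fix $n$ large. The time $t_n$ is good, and $G\le G(t_n)$ on $[0,t_n]$. Suppose all times in $[t_n,t]$ are good. Then $G\le\frac32G(t)$ on $[t-3G(t)^{-2},t]$, so all slightly later times are good. The set of good times is closed, so it contains $[t_n,T_+)$.
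\end{proof}

\subsection{Properties of the Jacobi operator}

In the ambient space we can write
\begin{equation}\label{eq:Q}
Q_u(w)=\int|\na w|^2-V_u(w,w),
\end{equation}
where $V_u$ is a symmetric bilinear form on $\R^m$ that is smooth in $u$ and quadratic in $\na u$.

\begin{lem}[The negative spectrum]\label{lem:spec}
Work at scale $\lam$, and let $u,u'$ be regular.
\begin{enumerate}
\item We have $\|\na w\|^2\le Q_u(w)+C\|w\|^2$. If $w$ is a linear combination of eigenfunctions with non-positive eigenvalues, then $\|w\|_{H^2}+\|w\|_{C^2}\le C\|w\|$.
\item For $\gamma>0$, the operator $H_u$ has at most $CE(u)/\gamma$ eigenvalues in $(-\infty,-\gamma]$.
\item Suppose that $\|u-u'\|_{C^1}\le\eps\le c$, and let $w$ be tangent along $u$. Then
\[
\|P(u')w-w\|_{H^1}\le C\eps\|w\|_{H^1},\qquad|Q_{u'}(P(u')w)-Q_u(w)|\le C\eps\|w\|_{H^1}^2 .
\]
Moreover $|\min(\mu_j(u),0)-\min(\mu_j(u'),0)|\le C\eps$ for every $j$.
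\end{enumerate}
\end{lem}

\begin{proof}
The first inequality in (1) follows from \eqref{eq:Q}. It shows that $H_u\ge-C$. So $\|H_uw\|+\|H_u^2w\|\le C\|w\|$ on the non-positive spectral subspace, and elliptic regularity gives the rest of (1).

For (2), let $w_1,\dots,w_D$ be orthonormal eigenfunctions with eigenvalues at most $-\gamma$. Applying (1) to all their linear combinations gives $\sum_i|w_i(x)|^2\le C$ for every $x$. By \eqref{eq:Q},
\[
\gamma D\le C\int|\na u|^2\sum_i|w_i|^2\le CE(u).
\]

The first two bounds in (3) follow from $P(u)w=w$ and \eqref{eq:Q}. The last follows from them, from (1), and from the min-max principle.
\end{proof}

\begin{lem}[Passing to the limit]\label{lem:limit}
Let $u_n$ have bounded energy and be regular at scales $\lam_n\to0$. Suppose that $\|\calT(u_n)\|_{L^\infty}\to0$ at these scales. For any points $x_n$, a subsequence of the maps $u_n(\exp_{x_n}(\lam_n\,\cdot\,))$ converges in $C^4_{\rm loc}(\R^2)$ to a harmonic map $\om$ of finite energy. Moreover:
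\begin{enumerate}
\item If $\liminf\lam_n^2\mu_1(u_n)\ge0$, then every non-constant such limit is stable.
\item If eigenvalues of $\lam_n^2H_{u_n}$ converge to $-\mu<0$, then for some non-constant such limit, $-\mu$ is an eigenvalue of $H_\om$ on $L^2(\R^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
The convergence follows from the Arzel\`a--Ascoli theorem.

For (1), let $\xi$ be a compactly supported smooth field along $\om$. Testing $Q_{u_n}$ with $P(u_n)\xi$ gives $Q_\om(\xi)\ge0$. The form $Q_\om$ is conformally invariant and points have zero capacity, so $\om$ is stable on $\Sp^2$.

For (2), work at scale $\lam_n$ and let $w_n$ be the eigenfunctions, with $\|w_n\|=1$. By \eqref{eq:Q}, $\mu/2\le C\int|\na u_n|^2|w_n|^2$. Both $\|w_n\|$ and $\|\na u_n\|$ are bounded. So there are points $x_n$ at which $|w_n|$ and $|\na u_n|$ are both bounded below. Center at these points, and pass to the limit using Lemma~\ref{lem:spec}(1).
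\end{proof}

\subsection{The difference of two solutions}

\begin{lem}\label{lem:diff}
Work at scale $\lam$. Let $u$ and $\ti u$ solve \eqref{eq:flow} with fields $f$ and $f+h$. Suppose that at time $t$ the map $u$ is regular and
\begin{equation}\label{eq:small}
\|\ti u-u\|_{C^1}\le\eps,\qquad\|\p_tu\|_{C^1}\le\eps,\qquad\|f\|_{L^\infty}\le\eps,
\end{equation}
where $\eps\le c$. Put $w:=P(u)(\ti u-u)$ and $H:=H_u$. Then, at time $t$, the following hold.
\begin{enumerate}
\item We have $|w|\simeq|\ti u-u|$, and $D_tw+Hw=P(u)h+r$ with $\|r\|\le C\eps(\|w\|_{H^1}+\|h\|)$.
\item Every time-dependent field $z$ along $u$ satisfies
\[
\Big|\frac{\mathrm d}{\mathrm dt}Q_u(z)-2\langle Hz,D_tz\rangle\Big|\le C\eps\|z\|_{H^1}^2 .
\]
\item Suppose that $h(t)=0$, that $w\ne0$, and that $\calN:=Q_u(w)/\|w\|^2\le0$. Then
\begin{equation}\label{eq:rayleigh}
\frac{\mathrm d}{\mathrm dt}\log\|w\|\ge-\calN-C\eps,\qquad\frac{\mathrm d\calN}{\mathrm dt}\le-\dist(\calN,\spec H)^2+C\eps .
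\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Write $v=\ti u-u$ and $P=P(u)$. Near each of its points, $N$ is a graph over its tangent space. So $v=w+\Theta$, where $\Theta=\Theta(u,w)$ is normal and vanishes to second order at $w=0$. In particular
\[
|\Theta|+|\na\Theta|\le C|w|(|w|+|\na w|).
\]
Next,
\[
D_tw=P(\p_tP)v+P\big[\calT(\ti u)-\calT(u)\big]+P\big(P(\ti u)-P\big)(f+h)+Ph .
\]
The first and third terms are bounded by $C\eps(|w|+|h|)$.

For the second term, recall that $\calT(u)-\Delta u$ is smooth in $u$ and quadratic in $\na u$. Recall also that the covariant linearization of $\calT$ at $u$ is $-H$. Hence the second term equals
\[
-Hw+P\Delta\Theta+O\big((|w|+|\na w|)^2\big).
\]
Since $P\Theta=0$, we have $P\Delta\Theta=-2\na P\cdot\na\Theta-(\Delta P)\Theta$. This contains no second derivatives of $w$, and (1) follows.

For (2), differentiate the definition of $Q_u$. Use $[D_t,D_i]=R(\p_tu,\p_iu)$ and $D_t\p_iu=D_i\p_tu$.

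For (3), Lemma~\ref{lem:spec}(1) and $\calN\le0$ give $\|w\|_{H^1}\le C\|w\|$. So $\|r\|\le C\eps\|w\|$, and the first inequality follows from (1). Put $y=(H-\calN)w$, which is orthogonal to $w$. By (1) and (2),
\[
\|w\|^2\frac{\mathrm d\calN}{\mathrm dt}\le2\langle y,D_tw\rangle+C\eps\|w\|^2=-2\|y\|^2+2\langle y,r\rangle+C\eps\|w\|^2\le-\|y\|^2+C\eps\|w\|^2 .
\]
The spectral theorem gives $\|y\|\ge\dist(\calN,\spec H)\|w\|$.
\end{proof}

\section{Proofs of the main results}

\subsection{Stages}\label{sec:stages}

In Sections \ref{sec:stages}--\ref{sec:pf1} we fix $u_0$, a time $T\in(0,\infty]$, and numbers $M$ and $\bar E$. We only consider fields that satisfy
\begin{equation}\label{eq:standing}
\sup_t\|f(t)\|_{C^4}\le M,\qquad E(u_0)+\frac12\int_0^T\|f\|^2\ud t\le\bar E .
\end{equation}
By \eqref{eq:energy}, $E(u(t))\le\bar E$ and $\int\|\p_tu\|^2\le2\bar E$. The phrase ``$n$ large'' refers to a threshold that is uniform over these fields. Put $\lam_n=2^{-n}$.

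\begin{defn}[Stages]
Let $\delta>0$. We say that \emph{level $n$ is reached} if the time $t_n$ exists. In that case the \emph{$n$-th stage} is the largest interval starting at $t_n$ on which the solution exists and
\[
\|u(t)-u(t_n)\|\le\delta\lam_n .
\]
We denote its right endpoint by $t_n'$, and we call $S_n:=\lam_n^{-2}(t_n'-t_n)$ its \emph{duration}.
\end{defn}

\begin{lem}[Short stages dissipate energy]\label{lem:stage}
Let $\delta\le c$ and let $n$ be large. Suppose that level $n$ is reached. Then $u$ is regular at scale $\lam_n$ on $[t_n-\lam_n^2,t_n]$ and on the $n$-th stage. If level $n+1$ is also reached, then $t_n'<t_{n+1}$. Moreover, for every large $n_1$,
\begin{equation}\label{eq:sum}
\sum_{\substack{n\ge n_1\\ \text{level }n+1\text{ is reached}}}\frac1{S_n}\le\frac{2\bar E}{\delta^2}.
\end{equation}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:local}(1), $t_n\ge2\lam_n^2$ for $n$ large. Up to time $t_{n+1}$, or at all times if level $n+1$ is not reached, we have $G\le2/\lam_n$. So Lemma~\ref{lem:local}(3) shows that $u$ is regular at scale $\lam_n$ from time $t_n-\lam_n^2$ on, for as long as this bound holds.

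On the part of the stage where it holds, \eqref{eq:interp} gives $G\le(1+C\delta^{1/3})2^n\le\frac32\,2^n$. Hence $t_{n+1}$ does not belong to the stage, and the regularity claim follows.

If level $n+1$ is reached, we conclude that $t_n'<t_{n+1}$ and $\|u(t_n')-u(t_n)\|=\delta\lam_n$. By the Cauchy--Schwarz inequality,
\[
\delta^2\lam_n^2\le S_n\lam_n^2\int_{t_n}^{t_n'}\|\p_tu\|^2\ud t .
\]
These intervals are disjoint, so summing gives \eqref{eq:sum}.
\end{proof}

\subsection{Lengths of unstable stages}

For $\gamma\in(0,1]$, we call level $n$ \emph{$\gamma$-unstable} if it is reached and
\[
\lam_n^2\mu_1(u(t_n))\le-\gamma .
\]
The next lemma is the main step. It says that a long unstable stage requires exponentially fine tuning of the field.

\begin{lem}[Escape lemma]\label{lem:escape}
Let $\gamma\in(0,1]$. There are $K\ge1$, $\chi\in C_c^\infty((0,1))$ and $\delta_0>0$, depending only on $\Sigma,N,\bar E,\gamma$, such that the following holds for $\delta\le\delta_0$ and $n$ large.

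Let $V_n$ be the span of the eigenfunctions of $-\Delta$ in $L^2(\Sigma;\R^m)$ with eigenvalues at most $K^2\lam_n^{-2}$. Suppose that level $n$ is $\gamma$-unstable. Then there is $e\in V_n$, depending only on $u(t_n)$, with $0<\|e\|\le\lam_n$ and with the following property. For $a\in[t_n,t_n+\lam_n^2]$ define the pulse
\begin{equation}\label{eq:pulse}
h(t,x):=\lam_n^{-2}\chi\big(\lam_n^{-2}(t-a)\big)e(x).
\end{equation}
If $f$ and $f+\sigma h$ both satisfy \eqref{eq:standing}, and if both $n$-th stages have duration at least $S\ge3$, then
\[
|\sigma|\le4e^{-\gamma S/4}.
\]
\end{lem}

The two solutions agree up to time $a$, so they have the same $t_n$ and the same $u(t_n)$. Elliptic estimates at scale $\lam_n$ show that, in the original variables,
\begin{equation}\label{eq:pulsenorm}
\|h\|_{C^k}\le C(k,K,\chi)\,2^{(2k+2)n}.
\end{equation}

\begin{proof}
Work at scale $\lam_n$ and write $\bar u=u(t_n)$. Let $u$ and $\ti u$ be the two solutions, and suppose $\sigma\ne0$. We will choose $K$, then a number $\eta\in(0,1)$, then $\eps\le\eta$, and finally $\delta_0$. We take $\chi\in C_c^\infty((0,\eta))$ with $0\le\chi\le2/\eta$ and $\int\chi=1$.

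By Lemma~\ref{lem:stage}, \eqref{eq:interp} and Lemma~\ref{lem:slow}, we can arrange that on $J:=[t_n,t_n+S]$ the map $u$ is regular, \eqref{eq:small} holds, and $\|u-\bar u\|_{C^1}\le\eps$. For this it suffices that $\delta_0$ is small and $n$ is large.

\textbf{Step 1: a spectral gap.} By Lemma~\ref{lem:spec}(2), the operator $H_{\bar u}$ has at most $D:=C\bar E/\gamma$ eigenvalues in $[-3\gamma/4,-\gamma/2]$. So there is $\theta\in[\gamma/2,3\gamma/4]$ such that
\[
\dist(-\theta,\spec H_{\bar u})\ge2g,\qquad g:=\frac{\gamma}{16(D+1)} .
\]
If $\eps$ is small, Lemma~\ref{lem:spec}(3) gives
\begin{equation}\label{eq:gap}
\dist(-\theta,\spec H_{u(t)})\ge g\qquad\text{for all }t\in J .
\end{equation}

\textbf{Step 2: the effect of the pulse.} Let $w_0$ be an eigenfunction of $H_{\bar u}$ for $\mu_1(\bar u)$, with $\|w_0\|=1$. Let $e$ be its orthogonal projection onto $V_n$. By Lemma~\ref{lem:spec}(1),
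\[
\|e\|_{H^2}\le C,\qquad\|e-w_0\|_{H^1}\le C/K .
\]
Put
\[
w:=P(u)(\ti u-u),\qquad X(t):=\int_0^{t-a}\chi,\qquad z:=w-\sigma X(t)P(u)e .
\]
Then $z(a)=0$. We have $\|H_u(P(u)e)\|+\|D_t(P(u)e)\|\le C$ and $\eps\chi\le2$. So Lemma~\ref{lem:diff}(1) gives
\[
D_tz+H_uz=\rho,\qquad\|\rho\|\le C\big(\|z\|_{H^1}+|\sigma|\big).
\]
Let $Y:=Q_u(z)+C_1\|z\|^2$, where $C_1$ is so large that $Y\simeq\|z\|_{H^1}^2$. By Lemma~\ref{lem:diff}(2),
\[
Y'\le-2\|H_uz\|^2+2\|H_uz\|\|\rho\|+C\|z\|\|\rho\|+CY\le CY+C\sigma^2 .
\]
Hence $\|z(a+\eta)\|_{H^1}\le C|\sigma|\sqrt\eta$. Since $X(a+\eta)=1$, this yields
\[
\big\|\sigma^{-1}w(a+\eta)-P(u(a+\eta))w_0\big\|_{H^1}\le C\big(\sqrt\eta+K^{-1}\big).
\]
Recall that $Q_{\bar u}(w_0)\le-\gamma$. Take $K$ large and $\eta,\eps$ small, depending on $\gamma$. Then Lemma~\ref{lem:spec}(3) shows that $\calN=Q_u(w)/\|w\|^2$ satisfies
\[
\calN(a+\eta)<-\frac{3\gamma}4\le-\theta,\qquad\text{and}\qquad\|w(a+\eta)\|\ge\frac{|\sigma|}2 .
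\]

\textbf{Step 3: amplification.} After time $a+\eta$ the two fields coincide, so \eqref{eq:rayleigh} applies. Take $\eps$ so small that the error $C\eps$ there is less than $\min(g^2,\gamma/4)$. As long as $\calN\le-\theta$, the norm $\|w\|$ increases, so $w$ stays non-zero. At a time when $\calN=-\theta$, \eqref{eq:gap} gives $\calN'\le-g^2+C\eps<0$. Therefore $\calN<-\theta$ on $[a+\eta,t_n+S]$, and on this interval
\[
\frac{\mathrm d}{\mathrm dt}\log\|w\|\ge\theta-C\eps\ge\frac\gamma4 .
\]
The interval has length at least $S-2$. Both solutions stay within distance $\delta$ of $\bar u$, so
\[
\frac{|\sigma|}2e^{\gamma(S-2)/4}\le\|w(t_n+S)\|\le2\delta\le1 .\qedhere
\]
\end{proof}

\begin{cor}[Long unstable stages are improbable]\label{cor:prob}
Let $T<\infty$ and let $\bP$ be non-degenerate. Let $\gamma\in(0,1]$ and $\delta\le\delta_0$, and put $L:=4(2k+5)/\gamma$. Let $A_n$ be the set of fields satisfying \eqref{eq:standing} for which level $n$ is $\gamma$-unstable and $S_n\ge Ln$. Then for $n$ large,
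\[
\bP(A_n)\le C(T,k,\bar E,\gamma)\,B\,2^{-n}.
\]
\end{cor}

\begin{proof}
The sets considered here are Borel, by continuous dependence. For each positive multiple $a$ of $\lam_n^2$ with $a+\lam_n^2\le T$, let $A_{n,a}$ be the set of $f\in A_n$ with $a-\lam_n^2<t_n\le a$. There are at most $T4^n$ such sets, and they cover $A_n$.

Fix $a$, and let $\mathcal V\subset\calH$ be the finite-dimensional space of all functions \eqref{eq:pulse} with $e\in V_n$. We can write $f=f'+f''$, where $f'$ and $f''$ are independent and $f'$ is a standard Gaussian vector in $(\mathcal V,\|\cdot\|_\calH)$; see \cite[Chapter 3]{Bog}.

Condition on $f''$. Since $f'$ vanishes up to time $a$, this determines the solution up to time $a$. So it determines whether $t_n\in(a-\lam_n^2,a]$ and whether level $n$ is $\gamma$-unstable. If both hold, it also determines the pulse $h\in\mathcal V$ of Lemma~\ref{lem:escape}.

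By that lemma, the set $\{f'\in\mathcal V:f'+f''\in A_{n,a}\}$ meets each line parallel to $h$ in a set of diameter at most $4e^{-\gamma Ln/4}\|h\|_\calH$. The standard Gaussian density on a line is less than one. Fubini's theorem and \eqref{eq:pulsenorm} therefore give
\[
\bP(A_{n,a})\le C(k,\bar E,\gamma)\,B\,2^{(2k+2)n}e^{-(2k+5)n}.
\]
Now sum over $a$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}

It suffices to consider fields with $\|f\|_{\calF_T}\le M$, for each integer $M$. These satisfy \eqref{eq:standing} with $\bar E=E(u_0)+\frac12TM^2|\Sigma|$. For $j\in\mathbb N$, apply Corollary~\ref{cor:prob} with $\gamma=1/j$ and with a suitable $\delta=\delta_j$. By the Borel--Cantelli lemma, almost every $f$ has the following property: for each $j$, all but finitely many $(1/j)$-unstable levels satisfy $S_n<L_jn$, where $L_j=4(2k+5)j$.

Fix such a field, and suppose that the solution blows up. Then every large level is reached. Let $U_j$ be the set of $(1/j)$-unstable levels. By \eqref{eq:sum},
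\[
\sum_{n\in U_j}\frac1n<\infty ,
\]
so $U_j$ has density zero. By a diagonal argument, there is a set $\mathcal I$ of density one that meets each $U_j$ in a finite set. Thus
\[
\liminf_{\mathcal I\ni n\to\infty}\lam_n^2\mu_1(u(t_n))\ge0 .
\]

By Lemma~\ref{lem:stage}, $u$ is regular at scale $\lam_n$ on $[t_n-\lam_n^2,t_n]$. The dissipation on this interval tends to zero, because $t_n\to T_+$. Lemma~\ref{lem:slow} then shows that $\|\calT(u(t_n))\|_{L^\infty}\to0$ at scale $\lam_n$. So Lemma~\ref{lem:limit}(1) applies, and every smallest bubble along $(t_n)_{n\in\mathcal I}$ is a stable harmonic sphere. Centering at a maximum point of $|\na u(t_n)|$ produces one. \qed

\subsection{Proof of Theorem \ref{thm:1}}\label{sec:pf1}

We first claim that there is $\gamma=\gamma(\Sigma,N,\bar E)\in(0,1]$ such that, for $\delta$ small and $n$ large,
\begin{equation}\label{eq:long}
S_n\ge1\quad\Longrightarrow\quad\text{level $n$ is $\gamma$-unstable.}
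\end{equation}
If not, there are $\delta_j\to0$, levels $n_j\to\infty$ and solutions $u_j$ with $S_{n_j}\ge1$ and $\lam_{n_j}^2\mu_1(u_j(t_{n_j}))>-1/j$. By Lemma~\ref{lem:slow}, the tension of $u_j(t_{n_j})$ tends to zero at scale $\lam_{n_j}$. Center at a maximum point of the gradient. Lemma~\ref{lem:limit}(1) then produces a stable harmonic sphere, contrary to the hypothesis.

Fix this $\gamma$, and fix $\delta\le\delta_0$ such that \eqref{eq:long} holds.

\textbf{Random fields.} Take $\bar E=E(u_0)+\frac12TM^2|\Sigma|$. Let $\|f\|_{\calF_T}\le M$, and suppose that level $n_2+1$ is reached. Let $n_1\le n_2$ be large. If $f\notin A_n$ for all $n\in[n_1,n_2]$, then \eqref{eq:long} shows that $S_n<Ln$ for these $n$. So by \eqref{eq:sum},
\[
\frac1L\log\frac{n_2}{n_1}\le\frac{2\bar E}{\delta^2}.
\]
Put $\alpha:=\frac12\exp(-2L\bar E/\delta^2)$. For $n_2$ large this inequality fails with $n_1=\lceil\alpha n_2\rceil$. Hence $f\in A_n$ for some $n\ge\alpha n_2$. By Corollary~\ref{cor:prob}, this event has probability at most $CB2^{-\alpha n_2}$, which proves \eqref{eq:tail}. Letting $\Lambda\to\infty$ and then $M\to\infty$ shows that blow-up has probability zero.

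\textbf{Generic fields and deformation.} Openness follows from continuous dependence. We prove density and the last statement together. Let $f_0$ be a smooth field on $[0,T]$ with $T<\infty$, or let $f_0=0$ and $T=\infty$. Let $k\ge4$ and $\eps>0$. Choose $M$ and $\bar E$ such that \eqref{eq:standing} holds for all $f_0+h$ with $\|h\|_{C^4}\le1$ and with $h$ supported in a set of times of measure at most one. Put $L=4(2k+5)/\gamma$, and fix a large $n_1$.

Start with $f=f_0$, and go through the levels $n=n_1,n_1+1,\dots$ in turn.
\begin{itemize}
\item If level $n$ is not reached for the current field, stop.
\item If $S_n<Ln$, leave the field unchanged.
\item If $S_n\ge Ln$, then level $n$ is $\gamma$-unstable by \eqref{eq:long}. Add to the field the function $\sigma_nh_n$, where $h_n$ is the pulse \eqref{eq:pulse} with $a=t_n$, and $\sigma_n=2^{-(2k+3)n}$.
\end{itemize}
By \eqref{eq:pulsenorm}, $\|\sigma_nh_n\|_{C^k}\le C(k,K,\chi)2^{-n}$. So if $n_1$ is large, the sum of all added pulses has $C^k$ norm less than $\min(\eps,1)$, and \eqref{eq:standing} always holds. In the third case $\sigma_n>4e^{-\gamma Ln/4}$, so Lemma~\ref{lem:escape} shows that the new field has $S_n<Ln$.

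Later pulses are supported after $t_{n+1}>t_n'$, so they do not alter the $n$-th stage. Hence, if the procedure reaches level $n_2+1$, the current solution has $S_n<Ln$ for all $n\in[n_1,n_2]$. By \eqref{eq:sum} this bounds $n_2$, and the procedure stops. The final field differs from $f_0$ by finitely many pulses. Its solution has $\sup G<\infty$, so it exists on the whole time interval. This proves density.

Now let $T=\infty$. The final field vanishes for large times. By parabolic regularity all derivatives of $u$ are bounded, and $\int_0^\infty\|\p_tu\|^2<\infty$. Choose $s_j\to\infty$ with $\|\p_tu(s_j)\|\to0$. A subsequence of $u(s_j)$ converges smoothly to a harmonic map, and this map is homotopic to $u_0$. \qed

\subsection{Proof of Theorem \ref{thm:3}}

From now on $f=0$ and $\lam(t):=1/G(t)$. For rational $\theta,g\in(0,1]$ we will choose small numbers $\eps=\eps(\theta,g)$ and $\kappa=\kappa(\theta,g)$. For rational $s>0$, let $\calU(\theta,g,s)$ be the set of $u_0$ such that $s<T_+<\infty$ and the following hold for all $t\in[s,T_+)$:
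\begin{enumerate}
\item[(i)] $\lam(t)\le1$, and at scale $\lam(t)$ the map $u(t)$ is regular and $\|\p_tu(t)\|_{C^1}\le\eps$;
\item[(ii)] $\lam(t)^2\mu_1(u(t))<-\theta$ and $\dist\big(-\theta,\lam(t)^2\spec H_{u(t)}\big)\ge g$;
\item[(iii)] $\int_s^{T_+}\|\p_tu\|^2\le\kappa$.
\end{enumerate}
We show that every datum violating the conclusion of the theorem lies in one of these countably many sets, and that each set is nowhere dense.

\textbf{Step 1: a persistent gap.} Suppose that $T_+<\infty$, and that $\calB(u)$ is countable modulo symmetries and contains no stable sphere. By Lemma~\ref{lem:alltimes}, we can apply Lemma~\ref{lem:limit} along every sequence of times tending to $T_+$. Part (1), applied at maximum points of $|\na u|$, gives
\[
\limsup_{t\to T_+}\lam(t)^2\mu_1(u(t))<0 .
\]
Let $\mathcal S$ be the set of limit points of $\lam(t)^2\spec H_{u(t)}$ as $t\to T_+$. This set is closed. By part (2), each negative element of $\mathcal S$ is an $L^2$ eigenvalue of $H_\om$ for some $\om\in\calB(u)$. These eigenvalues are invariant under the symmetries, so $\mathcal S\cap(-\infty,0)$ is countable. Hence there are arbitrarily small rational $\theta>0$ with $-\theta\notin\mathcal S$.

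It follows that (ii) holds near $T_+$ for suitable $\theta$ and $g$. If $s$ is close to $T_+$, then (i) and (iii) hold as well, by Lemma~\ref{lem:alltimes} and \eqref{eq:energy}. So $u_0\in\calU(\theta,g,s)$.

\textbf{Step 2: the perturbation.} Let $u_0\in\calU(\theta,g,s)$. Consider smooth solutions of the linearized equation $D_t\xi=-H_{u(t)}\xi$ on $[0,s]$. We claim that their values $\xi(s)$ are dense in $H^1$.

Suppose that $\zeta_s\in H^{-1}$ annihilates all these values. Solve $D_t\zeta=H_{u(t)}\zeta$ backward in time from $\zeta(s)=\zeta_s$. The pairing $\langle\zeta,\xi\rangle$ is constant, so $\zeta(0)=0$. After trivializing the bundle by parallel transport in $t$, this is a linear parabolic system with smooth coefficients. Backward uniqueness \cite{LM} gives $\zeta=0$, which proves the claim.

By (ii) and the claim, we can choose $\xi$ with $Q_{u(s)}(\xi(s))<-\theta G(s)^2\|\xi(s)\|^2$. Let $\ti u$ be the solution with data $\exp_{u_0}(\sigma\xi(0))$, and put $w=P(u)(\ti u-u)$. Then $\sigma^{-1}w(s)\to\xi(s)$ in $C^1$ as $\sigma\to0$. So for small $\sigma\ne0$, the quotient $\calN=Q_u(w)/\|w\|^2$ satisfies $\calN(s)<-\theta G(s)^2$.

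\textbf{Step 3: amplification.} Let $s'$ be the first time after $s$ at which $\|\ti u-u\|_{C^1}=\eps$ at scale $\lam(s')$. Set $s'=T_+$ if there is no such time. The solution $\ti u$ exists on $[s,s')$, and also at $s'$ if $s'<T_+$. By (i),
\begin{equation}\label{eq:Gslow}
|(G^{-2})'|\le2\eps\qquad\text{almost everywhere on }[s,T_+).
\end{equation}
Suppose that $\calN+\theta G^2$ first vanishes at some time $t\in(s,s')$. Work at the fixed scale $\lam(t)$. By \eqref{eq:rayleigh}, (ii) and \eqref{eq:Gslow}, the upper derivative of $\calN+\theta G^2$ at $t$ is at most $-g^2+C\eps$. This is negative if $\eps$ is small, a contradiction. So $\calN<-\theta G^2$ on $[s,s')$, and for $\eps$ small \eqref{eq:rayleigh} gives
\begin{equation}\label{eq:grow}
\frac{\mathrm d}{\mathrm dt}\log\|w\|\ge\frac\theta2G^2\qquad\text{on }[s,s').
\end{equation}
Since $G^{-2}\to0$ as $t\to T_+$, \eqref{eq:Gslow} implies $\int_s^{T_+}G^2=\infty$. As $\|w\|$ is bounded, we conclude that $s'<T_+$.

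\textbf{Step 4: loss of energy.} By continuous dependence, $s'\to T_+$ as $\sigma\to0$. So for small $\sigma$ the interval $[s'-\lam(s')^2,s']$ lies in $[s,s']$. By \eqref{eq:Gslow}, $G$ varies on it by a factor $1+O(\eps)$. Hence $\ti u(s')$ is regular at scale $\lam(s')$, by Lemma~\ref{lem:local}(3).

Work at this scale. By \eqref{eq:interp}, $\|w(s')\|\ge c\eps^3$. By \eqref{eq:grow}, $\|w(s'-1)\|\le e^{-\theta/4}\|w(s')\|$. Since $|\p_tw|\le C(|\p_tu|+|\p_t\ti u|)$, we obtain
\[
c\theta\eps^3\le\|w(s')\|-\|w(s'-1)\|\le C\sqrt\kappa+C\Big(\int_s^{s'}\|\p_t\ti u\|^2\Big)^{1/2}.
\]
If $\kappa$ is small in terms of $\theta$ and $\eps$, it follows that $\int_s^{s'}\|\p_t\ti u\|^2>\kappa$.

Let $\mathcal O$ be the set of data whose solution satisfies $\int_s^t\|\p_tu\|^2>\kappa$ for some $t\in(s,T_+)$. This set is open, and it is disjoint from $\calU(\theta,g,s)$ by (iii). We have just shown that its closure contains $\calU(\theta,g,s)$. Therefore $\calU(\theta,g,s)$ is nowhere dense. \qed

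\begin{proof}[Proof of Corollary \ref{cor:8pi}]
By Calabi \cite{Cal}, a harmonic sphere in $\Sp^d$ with energy less than $8\pi$ is a conformal diffeomorphism onto a great two-sphere. It has energy $4\pi$.

Let $E(u_0)<8\pi$ and $T_+<\infty$, and let $\om\in\calB(u)$ be obtained from times $s_n$ and centers $x_n$. The maximum points of $|\na u(s_n)|$ lie within distance $O(1/G(s_n))$ of $x_n$. Otherwise, centering at them would produce a second bubble, and the energy would be at least $8\pi$. Hence $\|\na\om\|_{L^\infty}=1$.

Up to an isometry of $\Sp^d$, the map $\om$ is a translated and dilated inverse stereographic projection. The normalization $\|\na\om\|_{L^\infty}=1$ fixes the dilation. So $\calB(u)$ consists of a single map modulo symmetries, and this map is unstable because $d\ge3$. By Theorem~\ref{thm:3}, such data form a meagre set.
\end{proof}

\end{document}
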